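\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathbb A}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\hN}{\widehat N}
\newcommand{\hh}{\hat h}
\newcommand{\PS}{\mathfrak P}

\title{\textbf{Prescribed dual manifolds in every dimension,\\
and the parity of the face numbers of cubical polytopes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
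\maketitle

\begin{abstract}\noindent
For every $d\ge3$ we realize an arbitrary normal crossing immersion of a closed
$(d-2)$-manifold into $S^{d-1}$ by dual manifolds of a convex cubical
$d$-polytope. All other dual manifolds of the polytope are unknotted spheres, and
the immersion prescribes its whole $f$-vector modulo two. Schwartz and Ziegler
had obtained a realization theorem for $d=4$.

We then determine which parities occur. This gives the $\Z$-affine span of the
$f$-vectors of cubical $d$-polytopes, and of cubical PL spheres, in every
dimension, and answers questions of Babson and Chan. For $d\ge4$ the number of
vertices is always even. The number of facets can be odd exactly for
$d\in\{3,4,5,7,8,15,31,63,127\}$.
\end{abstract}

\noindent\textbf{Keywords:} Cubical polytopes, dual manifolds, normal crossing
immersions, $f$-vectors, multiple point manifolds, Kervaire invariant

\noindent\textbf{MSC 2020:} 52B05, 52B11, 52B12, 57Q35, 57R42, 55Q10

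\section{Introduction}

A convex polytope is \emph{cubical} when its facets are combinatorial cubes.
Slice every proper face of a cubical $d$-polytope through the middle, once for
each of its edge directions. The slices form a closed $(d-2)$-manifold that is
immersed into the boundary sphere with normal crossings. Its components are the
\emph{dual manifolds} of the polytope.

Babson \& Chan \cite{BC}, who attribute this construction to MacPherson and
Stanley, showed that cubical PL spheres realize all normal crossing immersions.
They used this to translate congruences for face numbers into statements about
multiple points. They asked for the complete list of congruences, and whether an
even-dimensional cubical sphere can have an odd number of vertices.

Convexity is harder to achieve. Schwartz \& Ziegler \cite{SZ} realized all
immersed surfaces by cubical $4$-polytopes, using a template for each local type
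of a surface in the cubical grid. One template lacks the symmetry needed to
continue by induction, and they left open even the existence of a cubical
$5$-polytope with an odd number of facets. Adiprasito \& Liu \cite{AL} later
showed that the cobordism class of the immersion classifies cubulations up to
flips. We know of no realization theorem for polytopes of dimension $d\ge5$.

We work with the polar polytope and describe it by a single convex inequality,
so that no templates are needed. The results are as follows.
\begin{itemize}
\item For all $d\ge3$, every normal crossing codimension one immersion into
$S^{d-1}$ is realized by dual manifolds of a cubical $d$-polytope. We also
control the remaining dual manifolds and the parity of every face number
(Section~\ref{sec:main}).
\item The Euler characteristics of all multiple point sets of such an immersion
are governed, modulo two, by at most one invariant with values in $\Z/2$
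(Section~\ref{sec:count}).
\item We list the dimensions in which this invariant can be nonzero
(Section~\ref{sec:odd}).
\item This yields the lattice of $f$-vectors of cubical $d$-polytopes for all $d$
(Section~\ref{sec:conseq}). For instance, all face numbers are even if $d=6$,
while $f_2$ and $f_4$ can be odd if $d=5,9,17,33,\dots$
\end{itemize}

For the empty immersion our construction is a polar form of Shephard's cubical
subdivision of a simplicial polytope \cite{Sh}. For the multiple points of the
highest multiplicity, the parity problem was treated by Eccles \cite{Ec} and
Lannes \cite{La}. From their work, and from Herbert \cite{He}, we take the idea of
reducing higher multiplicities to double points. Section~\ref{sec:odd} assembles
known stable homotopy theory, for which we claim no novelty.

\section{Basics}

Throughout, $n=d-1\ge2$. Simplices are identified with their vertex sets.

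\subsection{Normal crossing immersions}

Let $M$ be a closed PL $(n-1)$-manifold, not necessarily connected. A PL
immersion $j\colon M\looparrowright S^n$ is \emph{normal crossing} if each point
of $S^n$ has a PL chart in which the sheets through it are distinct coordinate
hyperplanes. Two immersions are \emph{PL-equivalent} if they differ by PL
homeomorphisms of source and target.

Let $\chi_k(j)\in\F$ be the Euler characteristic with compact supports, modulo
two, of the set of points with exactly $k$ preimages. This is the parity of the
number of open cells in any cell decomposition of that set. In particular,
$\chi_n(j)$ counts the $n$-fold points. The \emph{parity polynomial} of $j$ is
\[
F_j(s):=\sum_{k=0}^n\chi_k(j)\,s^k\ \in\ \F[s].
\]

\subsection{Dual manifolds}

Regard the faces of a cubical PL $n$-sphere $K$ as copies of $[-1,1]^k$, glued by
isometries. The midcubes $\{x_i=0\}$ form the \emph{dual immersion} of $K$. Its
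image is the $(n-1)$-skeleton of the dual cell complex. The sheets through the
cell dual to a $k$-cube correspond to the $k$ pairs of opposite facets of that
cube. Hence the parity polynomial of the dual immersion is $\sum f_k(K)s^k$
modulo two. If $K$ is the boundary of a polytope $P$, the dual cell complex is the
boundary of the polar polytope $P^*$.

\subsection{From PL immersions to cubical PL spheres}

We use two results of Babson \& Chan. The first is the construction of
\cite[Sect.~6]{BC}, in the form given in \cite[Sect.~2.5]{SZ}. The second is
\cite[Thm.~3.1]{BC}.

\begin{theorem}\label{thm:BC}
\begin{enumerate}
\item[(i)] Every normal crossing immersion into $S^n$ is PL-equivalent to the
immersion of a union of dual manifolds of a cubical PL $n$-sphere.
\item[(ii)] The $\Z$-affine span of the $f$-vectors of cubical $d$-polytopes
contains every solution of the cubical Dehn--Sommerville equations whose entries
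are even integers.
\end{enumerate}
\end{theorem}

\section{Cubical $d$-polytopes with prescribed dual manifold immersions}
\label{sec:main}

\subsection{From PL immersions to flat immersions}

Let $T$ be a simplicial $n$-sphere, with barycentric coordinates $t=(t_v)$. We
call an immersion into $|T|$ \emph{flat} if its sheets in each simplex $\sigma$
are the zero sets of a finite family $\G_\sigma$ of linear forms
$g(t)=\sum_{v\in\sigma}g_vt_v$, each given up to sign, such that:
\begin{enumerate}
\item[(F1)] All coefficients $g_v$ are nonzero, and both signs occur among them.
\item[(F2)] For $\sigma\subset\tau$, restriction is a bijection from the forms of
$\G_\tau$ that take both signs on $\sigma$ to $\G_\sigma$. It describes the gluing
of the sheets.
\item[(F3)] For $t$ in the relative interior of $\sigma$, the forms of $\G_\sigma$
that vanish at $t$ are linearly independent.
\end{enumerate}
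These conditions provide local coordinates:
\begin{enumerate}
\item[(LC)] If $t$ is in the relative interior of $\sigma\subset\tau$, then the
functions $t_v$ for $v\in\tau\setminus\sigma$, together with the forms of
$\G_\tau$ that vanish at $t$, are part of an affine coordinate system on the
affine hull of $\tau$.
\end{enumerate}

\begin{proposition}\label{prop:flat}
Every normal crossing immersion into $S^n$ is PL-equivalent to a flat immersion
into $|T|$, where $T$ is the boundary complex of a simplicial $d$-polytope and is
also the barycentric subdivision of a simplicial PL sphere.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:BC}(i) we may assume that $M$ is a union of dual manifolds of
a cubical PL sphere $K$. Some subdivision of $K$ is isomorphic to a triangulation
of the boundary of a $d$-simplex with the origin in its interior. Cut this
triangulation along all linear hyperplanes spanned by its $(n-1)$-faces. The
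result is a subdivision of $K$ that is isomorphic to the boundary complex of the
polar of a zonotope. Barycentric subdivision preserves polytopality \cite{ES}.
Applying it at least twice, and sufficiently often, we get a triangulation $T$ of
the required kind whose simplices have diameter less than~$1$ in the cube
coordinates.

Move each vertex of $T$ slightly within the relative interior of the cube that
carries it, so that all coordinates different from $\pm1$ become algebraically
independent. Then $T$ is still a subdivision of $K$. For a simplex $\sigma$, let
$\G_\sigma$ consist of those coordinates $\pm x_i$ of the smallest cube containing
$\sigma$ whose midcube belongs to $M$ and meets $\sigma$. Conditions (F1) and (F2)
are immediate.

Suppose that the coordinates $x_i$, $i\in I$, vanish at a point of $\sigma$. The
diameter bound gives $|x_i(v)|<1$ for all $i\in I$ and $v\in\sigma$. So the matrix
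$(x_i(v))$ has algebraically independent entries and hence maximal rank. Its
columns are dependent, so its rows are independent. This is (F3).
\end{proof}

\subsection{Main theorem ($(d-2)$-manifolds into cubical $d$-polytopes)}

\begin{theorem}\label{thm:main}
Let $d\ge3$, and let $j\colon M\looparrowright S^{d-1}$ be a normal crossing
immersion of a closed $(d-2)$-manifold. Then there is a cubical $d$-polytope $P$
with the following properties.
\begin{enumerate}
\item[(i)] The immersion into $\partial P$ of a suitable union of dual manifolds
of $P$ is PL-equivalent to $j$.
\item[(ii)] Every other dual manifold of $P$ is an embedded, unknotted
$(d-2)$-sphere.
\item[(iii)] We have $f_k(P)\equiv\chi_k(j)\pmod 2$ for $0\le k\le d-1$. In
particular, the number of facets of $P$ has the parity of the number of
$(d-1)$-fold points of $j$.
\end{enumerate}
\end{theorem}

Additional dual manifolds cannot be avoided in general, because the full dual
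immersion cuts the sphere into cells. The polytope is obtained as follows.

\begin{construction}[Cubical polytope from a flat immersion]\label{con}\

\noindent\textbf{Input:} A simplicial $d$-polytope $Q\subset\R^d$ with the origin
in its interior and boundary complex $T$, and a flat immersion into $|T|$.

\noindent\textbf{Output:} A cubical $d$-polytope $P$.
\begin{enumerate}
\item[\textbf{(1)}] \textbf{Folding along the sheets.} For $\sigma\in T$ and
$t\in\R^\sigma_{\ge0}$ put
\[
H_\sigma(t):=\sum_{v\in\sigma}t_v+\delta\sum_{g\in\G_\sigma}
\Bigl(|g(t)|-\sum_{v\in\sigma}|g_v|\,t_v\Bigr).
\]
A form contributes zero on every face on which it has constant sign. So by (F2)
the $H_\sigma$ define one function $H$ on the union of the orthants
$\R_{\ge0}^\sigma$. Fix $\delta>0$ so small that each
$H_\sigma-\frac12\sum t_v$ is nondecreasing in every variable. These functions
are also convex and nonnegative.

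\item[\textbf{(2)}] \textbf{A convex function.} For each vertex $v$ of $Q$ and
$x\in\R^d$ let
\[
\varphi_v(x):=\max\{0,\langle v,x\rangle-1\},\qquad
\tau(x):=\{v:\langle v,x\rangle\ge1\}.
\]
On the polar $Q^*$, the set $\tau(x)$ is a face of $T$ or empty. By compactness
the same holds on $U:=\{x:\langle v,x\rangle<1+\eta\text{ for all }v\}$ for some
$\eta>0$. So $\Phi:=H\circ\varphi$ is defined on $U$. Near a point $x$, the map
$\varphi$ takes its values in $\R_{\ge0}^{\tau(x)}$. A convex nondecreasing
function of convex functions is convex. Hence $\Phi-\frac12\sum\varphi_v$ is
locally convex, and therefore convex on $U$.

\item[\textbf{(3)}] \textbf{Polarizing.} For small $\varepsilon$ with
$0<\varepsilon<\eta/2$ put
\[
R:=\{x\in U:\Phi(x)\le\varepsilon\},\qquad P:=R^*.
\]
On $R$ we have $\varphi_v\le2\varepsilon<\eta$. Thus $R$ is a convex polytope with
boundary $\{\Phi=\varepsilon\}$, and it contains $Q^*$ in its interior.
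\end{enumerate}
\end{construction}

\subsection{Correctness}

The sheets cut $T$ into a polytopal complex. For a cell $c$ of this complex, let
$\sigma(c)$ be the smallest simplex containing it, and let
$\G(c)\subset\G_{\sigma(c)}$ be the set of forms that vanish on it. Define a poset
\[
\Pi:=\{(c,\tau):\sigma(c)\subset\tau\in T\},\qquad
(c',\tau')\le(c,\tau)\ :\Longleftrightarrow\ c'\subset c\text{ and }\tau'\supset\tau .
\]

\begin{lemma}\label{lem:faces}
For small $\varepsilon$, the poset of nonempty proper faces of $R$ is $\Pi$.
\end{lemma}

\begin{proof}
For $x\in\partial R$, the vector $\varphi(x)$ is a positive multiple of a relative
interior point of a unique cell $c(x)$. Let $E(c,\tau)$ be the set of
$x\in\partial R$ with $c(x)=c$ and $\tau(x)=\tau$. It is defined by
$\Phi=\varepsilon$, by the signs of the functions $\langle v,x\rangle-1$, and by
the signs of $g(\varphi(x))$ for $g\in\G_{\sigma(c)}$. These amount to linear
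equations and strict linear inequalities. So $E(c,\tau)$ is convex and relatively
open, and it lies in a single relatively open face of $R$.

The set $E(c,\tau)$ is nonempty for small $\varepsilon$. Indeed, take a relative
interior point of the face of $Q^*$ that is polar to $\tau$. The vectors
$v\in\tau$ are linearly independent, so we can move this point to give the numbers
$\langle v,x\rangle-1$, $v\in\tau$, any sufficiently small values, while the other
inequalities remain strict. Relaxing the strict inequalities shows that the
closure of $E(c,\tau)$ is the union of the sets $E(c',\tau')$ with
$(c',\tau')\le(c,\tau)$.

Conversely, let $E$ be a relatively open proper face of $R$. On $E$, the constant
function $\Phi$ is the sum of the convex functions $\Phi-\frac12\sum\varphi_v$ and
$\frac12\varphi_v$. So each of these is affine on $E$, and each
$\langle v,x\rangle-1$ has constant sign there. Now $\Phi|_E$ is an affine
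function plus $\delta\sum_g|g\circ\varphi|$, where $\varphi|_E$ is affine. By the
same argument each $g\circ\varphi$ has constant sign on $E$. Thus $E$ lies in one
of the sets $E(c,\tau)$.
\end{proof}

\begin{lemma}\label{lem:cube}
The face of $P$ that is polar to $(c,\tau)$ is a combinatorial cube. Its pairs of
opposite facets are indexed by
$I(c,\tau):=(\tau\setminus\sigma(c))\sqcup\G(c)$.
\end{lemma}

\begin{proof}
Assign a sign vector in $\{0,+,-\}^{I(c,\tau)}$ to each
$(c',\tau')\ge(c,\tau)$. A form $g$, extended to $\tau$, gets its sign on the
relative interior of $c'$. A vertex $v$ gets $+$ if $v\in\sigma(c')$, it gets $0$
if $v\in\tau'\setminus\sigma(c')$, and it gets $-$ if $v\notin\tau'$. By (LC) at a
relative interior point of $c$, every sign vector occurs exactly once. The order
of $\Pi$ corresponds to the product of the orders $0<\pm$. This is the reversed
face poset of a cube.
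\end{proof}

\begin{lemma}\label{lem:homeo}
There is a PL homeomorphism $|T|\to\partial R$ that carries the sheets of the flat
immersion to the sheets of the dual immersion of $P$ that are indexed by forms.
\end{lemma}

\begin{proof}
For small $\lambda>0$, cut $|T|$ along the sheets and along the hypersurfaces
$t_v=\lambda$. An open cell of the resulting polytopal complex is described by the
three simplices
\[
\sigma=\{v:t_v>\lambda\}\ \subset\ \tau=\{v:t_v\ge\lambda\}\ \subset\
\rho=\{v:t_v>0\}
\]
and by the signs of the forms in $\G_\rho$. We claim that the sign patterns that
occur are exactly those of the cells $c$ with $\sigma(c)=\sigma$.

Given such a cell, use (LC) to move one of its relative interior points so that
$t_v=\lambda$ on $\tau\setminus\sigma$ and $t_v=\lambda/2$ on $\rho\setminus\tau$,
without changing any sign. Conversely, there are only finitely many patterns, so
we need only consider one that occurs for a sequence $\lambda\to0$. A limit of
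corresponding points lies in the closed simplex $\sigma$ and satisfies the sign
conditions weakly. By (LC) it can be moved to a relative interior point of
$\sigma$ with exactly these signs. This proves the claim.

So the cells are the triples $(c,\tau,\rho)$ with
$\sigma(c)\subset\tau\subset\rho\in T$. The faces of $(c,\tau,\rho)$ are the
triples $(c',\tau',\rho')$ with $c'\subset c$ and
$\tau\subset\tau'\subset\rho'\subset\rho$. Let $B(c,\tau)$ be the union of the
closed cells $(c,\tau,\rho)$ over all $\rho$. Its face poset is the product of the
face poset of $c$ with the poset of pairs $\tau'\subset\rho'$ of simplices
containing $\tau$. The second factor describes the standard cubical subdivision of
the cone over the link of $\tau$.

Hence $B(c,\tau)$ is a PL ball, and its boundary is the union of the
$B(c',\tau')$ with $(c',\tau')<(c,\tau)$. These balls form a PL cell decomposition
of $|T|$ with face poset $\Pi$. By Lemma~\ref{lem:faces}, coning cell by cell
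gives a PL homeomorphism to $\partial R$. On both sides, the sheet belonging to
$g$ consists locally of the cells $(c,\tau)$ with $g\in\G(c)$, and the sheets are
glued according to (F2).
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Construction~\ref{con} to the flat immersion of
Proposition~\ref{prop:flat}. The polytope $P$ is cubical by Lemma~\ref{lem:cube},
and (i) follows from Lemma~\ref{lem:homeo}.

The remaining sheets are indexed by vertices $v$. Those with index $v$ form the
set $\partial R\cap\{\langle v,x\rangle=1\}$. This hyperplane contains a facet of
$Q^*$, so it meets the interior of $R$. This gives (ii).

By Lemma~\ref{lem:cube},
\[
\sum_kf_k(P)s^k=\sum_c s^{|\G(c)|}\sum_{\tau\supset\sigma(c)}
s^{|\tau\setminus\sigma(c)|}.
\]
The inner sum enumerates the faces of the link of $\sigma(c)$, including the empty
face. This link is a join of barycentric subdivisions of simplicial spheres, some
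of which may be empty. Such a subdivision has an even number of vertices, by
Euler's formula. For $k\ge2$, its number of faces with $k$ vertices is divisible
by $k!$, since these faces are ordered partitions of simplices into $k$ blocks. So
the inner sum is $1$ modulo two. What remains is $\sum_cs^{|\G(c)|}=F_j(s)$, which
proves (iii).
\end{proof}

\section{Counting multiple points modulo two}\label{sec:count}

By Theorem~\ref{thm:main}, cubical polytopes, cubical PL spheres and immersions
all have the same parity polynomials. We now compute these polynomials. In this
section $n\ge3$.

\subsection{The stable class of an immersion}

The Thom space of the universal line bundle is $\RP^\infty$. So the
Pontryagin--Thom construction assigns to $j$ a stable homotopy class
$f\in\pi_n^S(\RP^\infty)$; the cube coordinates from Theorem~\ref{thm:BC}(i)
supply the tubular neighborhoods. Every class arises from a smooth self-transverse
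immersion \cite{KS}, and hence, after triangulating, from a normal crossing PL
immersion.

Let $u$ generate $H^1(\RP^\infty;\F)$. Write $\Ext^*$ for the $E_2$-term of the
mod~$2$ Adams spectral sequence of $\RP^\infty$, and let $\hh_a\in\Ext^0$ be dual
to $u^{2^a-1}$. The classes $\hh_a$ with $a\ge1$ form a basis of $\Ext^0$. The
products $\hh_ah_b$ with $a\ge1$, $b\ge0$, $b\ne a-1$ form a basis of $\Ext^1$,
and $\hh_ah_{a-1}=0$ \cite{CLM,Lin}.

If $n$ is even, then $f$ is trivial in homology, and its mapping cone defines a
class in $\Ext^1$. For $1\le i\le n/2$ we have $\Sq^{n+1-i}u^i=0$ in $\RP^\infty$.
So in the cone this class is a multiple $\kappa_i(f)\in\F$ of the class of the new
cell. The extension $\hh_ah_b$ is pulled back from the two-cell module $h_b$ along
the functional $\hh_a$, so it contributes to $\kappa_i$ only for $i=2^a-1$. Hence
\begin{equation}\label{eq:kappa}
\kappa_i(f)=0\quad\text{unless}\quad n=2^a+2^b-2,\ \ 1\le a\le b,\ \ i=2^a-1 .
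\end{equation}
In the remaining case, $\kappa_i(f)$ is the coefficient of $\hh_ah_b$. Note that
$n$ determines $a$ and $b$.

\begin{theorem}\label{thm:parity}
If $n$ is odd, then $F_j(s)=\langle u^n,f_*[S^n]\rangle\,(s^{n-1}+s^n)$.
If $n$ is even, then $F_j=0$ unless $n=2^a+2^b-2$ with $1\le a\le b$. In that
case, with $m=2^a-1$,
\[
F_j(s)=\begin{cases}
\kappa_1(f)\,(s^2+s^4)&\text{if }a=1,\\
\kappa_m(f)\,(s^{2m-2}+s^{2m})&\text{if }a\ge2.
\end{cases}
\]
\end{theorem}

The proof occupies the rest of this section. Unless stated otherwise, cohomology
has coefficients in $\F[s]$, and components of degree greater than $n$ are
discarded.

\subsection{Transfers and norms}

A finite cover has an additive transfer $\tr$, which commutes with Steenrod
squares, and a multiplicative Evens norm $N$. We use the following standard
properties \cite{Ev,FM,Ta}.

The norm is natural and transitive. It takes the Euler class of a vector bundle to
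the Euler class of its direct image. It satisfies the \emph{distributive law}: for
covers $Y''\to Y'\to X$, the norm of $\tr x$ is the transfer of the norms of $x$
over all fiberwise sections of $Y''\to Y'$. In particular, the norm of a sum
expands as a sum over the subsets of the fiber.

For a double cover $\pi$ with class $e\in H^1$ and involution $x\mapsto\bar x$, we
have $e\cdot\tr x=0$ and
\[
N(x+x')=N(x)+N(x')+\tr(x\bar x'),\qquad N(\bar x)=N(x).
\]
For $x$ of degree $i$ we have
\begin{equation}\label{eq:SqN}
\Sq\,N(x)\equiv\sum_kN(\Sq^kx)(1+e)^{i-k}\quad\text{modulo transfers}.
\end{equation}
For a class $x$ of degree $i$ on the base, $N(\pi^*x)=\sum_ke^{i-k}\Sq^kx$, with
the scalars squared. Hence \emph{the operation $N\circ\pi^*$ commutes with
transfers}.

For a total class $y=\sum y_i$ we define $\hN(y)$ as follows. Take the product of
the cover with $\RP^\infty$, let $z$ be the new generator, form
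$N(\sum y_iz^{L-i})$ for a large power $L$ of two, and set $z=1$. The operation
$\hN$ is again multiplicative, transitive and distributive. For a virtual bundle
$V$ of rank zero, it takes $w(V)$ to the total Stiefel--Whitney class of the
direct image. For a double cover,
\begin{equation}\label{eq:hN}
\hN(y)=\sum_iN(y_i)(1+e)^{-i}+\sum_{i<k}\tr(y_i\bar y_k).
\end{equation}
So $\hN\circ\pi^*$ commutes with transfers as well.

For a cover $Y'\to X$, let $Y'^{(2)}$ be the cover formed by the unordered pairs
of distinct points in a fiber. It has the double cover of ordered pairs. A class
$x$ on $Y'$, pulled back by the first coordinate, has a norm $N(x)$ on $Y'^{(2)}$.

\begin{lemma}\label{lem:PS}
For $x\in H^{2k}(Y';\F)$ with $k\ge1$, the Pontryagin square satisfies
\[
\PS(\tr x)=\tr\PS(x)+2\tr N(x)\quad\text{in }H^{4k}(X;\Z/4).
\]
\end{lemma}

\begin{proof}
For covers of degree $r\ge2$, the universal example is the Borel construction $W$
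of the symmetric group acting on $K(\Z/2,2k)^r$. Let $W_1\subset W$ be the part
where at most one coordinate differs from the base point. On $W_1$ the last term
vanishes and the transfer of $x$ is an extension by zero, so the formula holds
there.

The pair $(W,W_1)$ has no homology below degree $4k$. Its integral homology in
degree $4k$ is $\Z/2$, generated by a map $S^{2k}\times S^{2k}\to W$ over which
the cover is trivial. The difference of the two sides comes from
$H^{4k}(W,W_1;\Z/4)$, so it suffices to check trivial covers. There the formula is
the identity $\PS(x+x')=\PS(x)+\PS(x')+2xx'$.
\end{proof}

\subsection{Replacing the immersion by a cover}

Let $G_r=\Z/2\wr\Sigma_r$. The $r$-fold point manifold $M_r$ consists of the
$r$-element subsets of the fibers of $j$. It is closed of dimension $n-r$, and its
normal bundle $\nu_r$ is classified by a map $M_r\to BG_r$.

A map $X\to BG_q$ gives a $q$-sheeted cover $Y_1\to X$ with a class
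$u\in H^1(Y_1)$. Let $Y_r$ be the cover formed by the $r$-element subsets $A$ of
the fibers. It maps to $BG_r$. We write $N_A$ and $\hN_A$ for the norms over the
points of $A$. Covers, maps of covers and classes that are pulled back from $BG_q$
are called \emph{natural}. If $X$ has the homology of $S^n$, we put
$\int_{Y'}y:=\langle\tr y,[X]\rangle$.

\begin{lemma}\label{lem:model}
There are an even number $q>2n+2$, a space $X$ with the integral homology of
$S^n$, and a map $X\to BG_q$, such that
\begin{equation}\label{eq:Mr}
\langle\beta,[M_r]\rangle=\int_{Y_r}N_A(u)\,\beta\qquad
\text{for }r\ge1,\ \beta\in H^{n-r}(BG_r).
\end{equation}
Moreover $\int_{Y_1}u^n=\langle u^n,f_*[S^n]\rangle$, and for even $n$ we have
$\int_{Y_2}e^{n-2i}N(u^i)=\kappa_i(f)$.
\end{lemma}

\begin{proof}
Let $C$ be the space of finite subsets of $\R^\infty$ with labels in $\RP^\infty$,
where points labeled by the base point are deleted. Then
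$C\simeq\Omega^\infty\Sigma^\infty\RP^\infty$ \cite{Se}. The class $f$ is
represented by the map $S^n\to C$ that records the sheets near a point, with their
normal coordinates as labels \cite{KS}.

By the Barratt--Priddy--Quillen--Segal theorem \cite{Se}, the plus construction
$BG_\infty^+$ is equivalent to $\Omega_0^\infty S^\infty\times C$. The second
projection is induced by the maps $BG_q\to C$ that delete the points labeled by
the base point. So $f$ lifts to $BG_q^+$ for all large $q$. Let $X$ be the
homotopy pullback of the acyclic map $BG_q\to BG_q^+$ along this lift. Then
$X\to S^n$ is a homology equivalence.

The class $N_A(u)\beta$ is the image of $\beta$ under the Thom isomorphism, and it
vanishes where one of the labels is the base point. Summing it over all
$r$-element subsets therefore defines a class on $C$. This class pulls back to the
Gysin image of $\beta$ from $M_r$ on $S^n$, and to the transfer from $Y_r$ on $X$.
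This proves \eqref{eq:Mr}.

The manifolds $M_1$ and $M_2$ represent $f$ and its second James--Hopf invariant
\cite{KS}. The value of $e^{n-2i}N(u^i)$ on the Hurewicz image of the latter is
the functional square $\kappa_i(f)$; this is the classical relation between Hopf
invariants and squares in the mapping cone \cite{Ec,La,LZ}.
\end{proof}

\begin{lemma}\label{lem:vanish}
\begin{enumerate}
\item[(i)] On every cover of $X$ we have $\int\Sq^kx=0$ for $k\ge1$.
\item[(ii)] Let $n$ be even. If a natural cover has a natural map to $Y_1$, then
every natural class on it has integral zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows by transferring to $X$. For (ii), transfer to $Y_1$. The natural
classes there come from $BG_1\times BG_{q-1}$. By homological stability,
$H^*(BG_q)\to H^*(BG_{q-1})$ is onto in degrees at most $n$. So these classes are
polynomials in $u$ with coefficients pulled back from $X$. Coefficients of degrees
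$1,\dots,n-1$ vanish. A coefficient of degree $n$ contributes a multiple of the
even number $q$. Finally, $u^n=\Sq^1u^{n-1}$.
\end{proof}

Let $n$ be even. On the double cover of $Y_2$, let $x$ be a homogeneous polynomial
of degree $i\ge1$ in $u$ and $\bar u$, with coefficient sum $\lambda\in\F[s]$. The
norm is additive modulo transfers, and these integrate to zero by
Lemma~\ref{lem:vanish}(ii). Hence
\begin{equation}\label{eq:poly}
\int_{Y_2}e^{n-2i}N(x)=\lambda^2\kappa_i(f).
\end{equation}

\subsection{A generating function}

For a subset $S$ of a fiber put $\A_S:=\hN_S(1+su)$. Let $\A\in H^*(X)$ be this
class for the whole fiber, and define
\[
\alpha(s):=\langle\A,[X]\rangle .
\]
Note that $\A=1$ in degrees less than $n$.

\begin{lemma}\label{lem:F}
We have $F_j(s)=\alpha(s)+\alpha(1)$.
\end{lemma}

\begin{proof}
A point with $k$ preimages lies under $\binom kr$ points of $M_r$. So
$F_j(1+t)=\sum_{r\ge1}\chi(M_r)t^r$; the term $r=0$ is $\chi(S^n)\equiv0$. Modulo
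two, $\chi(M_r)$ is the value of $w(M_r)=w(\nu_r)^{-1}$ on $[M_r]$. By
\eqref{eq:Mr} it equals $\int_{Y_r}\hN_A(u/(1+u))$. With $s=1+t$, the distributive
law gives
\[
F_j(s)=\Bigl\langle\hN\Bigl(1+\frac{tu}{1+u}\Bigr),[X]\Bigr\rangle
=\Bigl\langle\frac{\hN(1+su)}{\hN(1+u)},[X]\Bigr\rangle
=\alpha(s)+\alpha(1).\qedhere
\]
\end{proof}

It remains to show that $\alpha(s)$ is the polynomial displayed in
Theorem~\ref{thm:parity}, since that polynomial vanishes at $s=1$.

Let $Y=\bigsqcup_{r=0}^qY_r$ be the cover of all subsets. On it consider the
classes
\[
w:=\hN_A(1+u),\qquad y:=s^{|A|}(1+s)^{q-|A|}\,w .
\]
Here $w$ is the total Stiefel--Whitney class of a virtual bundle with finite
structure group. Expanding $\hN_A(1+u)$ shows that $w_1$ is the transfer of $u$
over the points of $A$, and that $w_2$ is the transfer of $N(u)$ over the pairs in
$A$. Since $1+su=(1+s)+s(1+u)$, the distributive law gives $\tr y=\A$, and so
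$\alpha(s)=\int_Yy_n$.

We also need the transfers over the subsets that contain one or two marked points.
Put
\[
\gamma(u):=\frac{1+u}{1+su}=\sum_k\gamma_ku^k,\qquad
\gamma_0=1,\quad\gamma_k=(1+s)s^{k-1}\ \ (k\ge1).
\]
In degrees less than $n$, the same expansion yields
\begin{equation}\label{eq:marked}
\sum_{A\ni p}y=s\,\gamma(u)\ \ \text{on }Y_1,\qquad
\sum_{A\supset\{p,p'\}}y=s^2\,\hN(\gamma(u))\ \ \text{on }Y_2 .
\end{equation}

\subsection{The cases $n\not\equiv0\bmod4$}

Let $n$ be odd. Wu's formula gives $w_n=\Sq^1w_{n-1}+w_1w_{n-1}$. By
Lemma~\ref{lem:vanish}(i) and \eqref{eq:marked},
\[
\alpha(s)=\int_Yw_1y_{n-1}=s\gamma_{n-1}\int_{Y_1}u^n
=(s^{n-1}+s^n)\int_{Y_1}u^n,
\]
as claimed.

Let $n\equiv2\bmod4$, so that $n\ge6$. Now Wu's formula gives
$w_n=\Sq^2w_{n-2}+w_2w_{n-2}$. Using \eqref{eq:marked}, \eqref{eq:hN} and
\eqref{eq:poly}, we get
\[
\alpha(s)=s^2\int_{Y_2}N(u)\,\hN(\gamma(u))
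=s^2\sum_{k\ge1}\gamma_k^2\binom{n-k-3}{k-1}\kappa_{k+1}(f).
\]
By \eqref{eq:kappa}, only $k=m-1$ can contribute, where $m=2^a-1$ and
$2\le a\le b$. The binomial coefficient is then $\binom{2^b-3}{2^a-3}$, which is
odd, and $s^2\gamma_{m-1}^2=s^{2m-2}+s^{2m}$. This is the claim.

\subsection{The case $n=4k$}

For a class $x$ of degree $i$ on $Y$, put
$\psi_i(x):=\int_{Y^{(2)}}e^{n-2i}N(x)$.

\paragraph{Step 1.} \emph{We have $\int_{Y^{(2)}}\hN(y)=0$.}

A point $\{A,B\}$ of $Y^{(2)}$ is given by the nonempty symmetric difference $D$
of $A$ and $B$, its unordered splitting into $D'=A\setminus B$ and
$D''=B\setminus A$, and the subset $A\cap B$ of the complement $D^c$. The class
$y$ is the product of the analogous classes for $D'\subset D$ and for
$A\cap B\subset D^c$.

The first factor has norm $(s+s^2)^{|D|}\hN_D(1+u)$. The second factor is pulled
back from $Y^{(2)}$, and $\hN\circ\pi^*$ commutes with transfers. So the sum of
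its norms over all choices of $A\cap B$ is
\[
\hN(\pi^*\A_{D^c})=\frac{\hN(\pi^*\A)}{\hN(\A_{D'}\A_{D''})}=\A_D^{-2}.
\]
The product of the two results depends only on $D$. A set $D$ has $2^{|D|-1}$
unordered splittings, so only $|D|=1$ contributes. That contribution is zero by
Lemma~\ref{lem:vanish}(ii).

\paragraph{Step 2.} \emph{Expansion.}

For $i<2k$ we have
\[
\int_{Y^{(2)}}\tr(y_i\bar y_{n-i})
=\langle\tr y_i\cdot\tr y_{n-i},[X]\rangle+\int_Yy_iy_{n-i}.
\]
The first term on the right is $\alpha(s)$ for $i=0$, and zero otherwise. So
Step~1 and \eqref{eq:hN} give
\begin{equation}\label{eq:expand}
\alpha(s)=\sum_{i=0}^{2k-1}\int_Yy_iy_{n-i}
+\sum_{i=1}^{2k}\binom{n-i-1}{i-1}\psi_i(y_i).
\end{equation}
For odd $i$ we have $y_iy_{n-i}=\Sq^1(y_{i-1}y_{n-i})$. So these terms of the
first sum vanish.

\paragraph{Step 3.} \emph{The rest of the first sum cancels against
$\psi_{2k}(y_{2k})$.}

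The formula of Wu and Thomas \cite{Th} for the Pontryagin square reads
\[
\PS(w_{2k})=p_k+2\Bigl(w_1\Sq^{2k-1}w_{2k}
+\sum_{i=0}^{k-1}w_{2i}w_{n-2i}\Bigr)\pmod 4 .
\]
Integrate it over one cover $Y_r$. The Pontryagin class $p_k$ is torsion, because
the structure group is finite. As $H^n(X;\Z)=\Z$, its integral is zero. The
multiple of $w_1$ is a transfer from the cover of subsets with a marked point, so
its integral is zero by Lemma~\ref{lem:vanish}(ii). Since $\tr w_{2k}=0$ on $X$,
Lemma~\ref{lem:PS} gives
\[
\int_{Y_r^{(2)}}N(w_{2k})=\sum_{i=0}^{k-1}\int_{Y_r}w_{2i}w_{n-2i}.
\]
Multiply by $s^{2r}(1+s)^{2q-2r}$ and sum over $r$. The pairs $\{A,B\}$ with
$|A|\ne|B|$ contribute to $\psi_{2k}(y_{2k})$ only products of transfers of degree
$2k$, which vanish. This proves the cancellation.

\paragraph{Step 4.} \emph{The terms $\psi_i(y_i)$ with $i<2k$.}

In this range $\psi_i$ is additive, because $e$ annihilates transfers. For $x$ of
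degree $h$ and $l\ge1$, formula \eqref{eq:SqN} gives
\[
\Sq^1(e^lN(x))=(l+h)\,e^{l+1}N(x),\qquad
\Sq^2(e^lN(x))=\tbinom{l+h}2e^{l+2}N(x)+e^lN(\Sq^1x).
\]
By Lemma~\ref{lem:vanish}(i), the first formula shows that $\psi_i=0$ for even $i$
with $0<i<2k$. The second then shows that $\psi_i(\Sq^1x)=0$ for odd $i<2k$. For
odd $i$ we have $y_i=\Sq^1y_{i-1}+w_1y_{i-1}$. Thus \eqref{eq:expand} becomes
\[
\alpha(s)=\sum_{i<2k,\ i\text{ odd}}\binom{n-i-1}{i-1}\psi_i(w_1y_{i-1}).
\]

The class $w_1y_{i-1}$ is the transfer of $uy_{i-1}$ from the cover of pairs
$(p,A)$ with $p\in A$. By the distributive law, $\psi_i(w_1y_{i-1})$ is the
integral of $e^{n-2i}N(uy_{i-1})$ over all $\{(p,A),(p',B)\}$ with $A\ne B$. The
part with $p=p'$ vanishes by Lemma~\ref{lem:vanish}(ii). For $p\ne p'$, we sum
over all $A$ and $B$ and then subtract the terms with $A=B$.

Apply the distributive law to the first of these sums. In the second, use that
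$N\circ\pi^*$ commutes with transfers. With \eqref{eq:marked} we obtain
\[
\psi_i(w_1y_{i-1})=\int_{Y_2}e^{n-2i}N\bigl(s\gamma_{i-1}u^i\bigr)
+\int_{Y_2}e^{n-2i}N\bigl(s^2u\,[\gamma(u)\gamma(\bar u)]_{i-1}\bigr),
\]
where the bracket denotes the component of degree $i-1$. By \eqref{eq:poly} this
is a multiple of $\kappa_i(f)$, and for $i=1$ it equals $(s^2+s^4)\kappa_1(f)$.
Since $4$ divides $n$, statement \eqref{eq:kappa} allows only $a=1$ and $i=1$.
Hence $\alpha(s)=(s^2+s^4)\kappa_1(f)$. This completes the proof of
Theorem~\ref{thm:parity}.\qed

\section{The dimensions of odd cubical polytopes}\label{sec:odd}

We now decide when the invariants in Theorem~\ref{thm:parity} can be nonzero.
Everything in this section is localized at~$2$. We use the following known
results, together with the low stable stems in Toda's notation \cite{To}.

\begin{enumerate}
\item[(H1)] The Kahn--Priddy map $\lambda\colon\RP^\infty\to S^0$ has Adams
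filtration one and sends $\hh_a$ to $h_a$. On the base point components, the
induced map of infinite loop spaces has a section \cite{KP}.

\item[(H2)] We have $d_2h_b=h_0h_{b-1}^2$, which is nonzero for $b\ge4$
\cite{Ad}. The class $h_a^2$ survives if and only if $a\le6$
\cite{MT,BJM,HHR,LWX}.

\item[(H3)] The groups $\Ext^{\le2}$ and the relations among decomposable classes
in $\Ext^3$ are determined in \cite{CLM}; see also \cite{Lin}. We need two
consequences. First, the only possible nonzero value of $d_2\hh_i$ is
$\hh_{i-1}h_{i-1}h_0$. Second, for $2\le a<b$ and $b\ge5$, the class
$\hh_ah_{b-1}^2h_0$ is not in the span of
\[
\hh_{a-1}h_{a-1}h_bh_0\quad\text{and, if }b\ge a+2,\quad
\hh_bh_{a-1}^2h_0,\ \ \hh_{b-1}h_{b-1}h_ah_0 .
\]

\item[(H4)] For $b\ge4$, Mahowald \cite{Ma} constructs a finite spectrum $X_b$
with a single top cell, of dimension $2^b-1$, and a map $X_b\to S^0$ in whose cone
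$\Sq^{2^b}$ is nonzero on the class of $S^0$. The shifted dual $\Sigma^{2^b}DX_b$
is the dual Brown--Gitler spectrum $T(2^{b-3})$ \cite{BP}. Every mod~$2$ homology
class of degree $r$ of a space is the image of the top class of $T(r)$ under a
stable map \cite{GLM}. See \cite{HK} for an account of these results.
\end{enumerate}

\begin{proposition}\label{prop:exist}
Let $n\ge3$.
\begin{enumerate}
\item[(i)] Some $f\in\pi_n^S(\RP^\infty)$ is nonzero in mod~$2$ homology if and
only if $n\in\{3,7\}$.
\item[(ii)] Let $n=2^a+2^b-2$ with $1\le a\le b$. Some $f\in\pi_n^S(\RP^\infty)$
has $\kappa_{2^a-1}(f)=1$ if and only if
\[
a=1,\quad\text{or}\quad a=b\le6,\quad\text{or}\quad
(a,b)\in\{(2,3),(2,4),(3,4)\}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By (H1), a class detected by $\hh_a$ or by $\hh_ah_a$ maps to one detected by
$h_a$ or by $h_a^2$, respectively. Conversely, classes detected by $h_a$ or
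$h_a^2$ lift along $\lambda$, and a lift has strictly smaller filtration. So it is
detected by $\hh_a$ or $\hh_ah_a$, the only candidates. With (H2), this proves (i)
and the case $a=b$ of (ii).

\smallskip\noindent\emph{The case $2\le a<b$, $b\ge5$.}
A class $f$ with $\kappa_{2^a-1}(f)=1$ would be detected by
$\hh_ah_b+\beta\,\hh_bh_a$ with $\beta\in\F$, where the second term is absent if
$b=a+1$. By the Leibniz rule, $d_2$ of this class is $\hh_ah_{b-1}^2h_0$ plus a
combination of the other classes listed in (H3). This is nonzero, so no such $f$
exists.

\smallskip\noindent\emph{The cases $(1,2)$, $(1,3)$ and $(2,3)$.}
Compose $\nu$ or $\sigma$ with the bottom cell, or compose $\sigma$ with a class
detected by $\hh_2$.

\smallskip\noindent\emph{The case $a=1$, $b\ge4$.}
Here $n=2^b$. Dualizing Mahowald's map gives $S^n\to T(2^{b-3})$. In its cone, the
conjugate square $\chi(\Sq^n)$ is nonzero on the class of degree one. Choose a map
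$T(2^{b-3})\to\RP^\infty$ under which $u^{2^{b-3}}$ pulls back nontrivially. This
power is a Steenrod operation applied to $u$, so $u$ pulls back nontrivially too.
Hence in the cone of the composite $f$, the operation $\chi(\Sq^n)$ takes $u$ to
the class of the new cell. This does not happen in the extension $\hh_bh_1$, since
the submodule generated by $u$ contains only the powers $u^{2^i}$. So $\hh_1h_b$
has coefficient one.

\smallskip
For the last two cases we use a standard consequence of $d_2h_4=h_0h_3^2$. Let $g$
be a map from $S^{15}$ to $S^0\cup_2e^1$ that projects to $\sigma^2$, or to
$S^0\cup_{2\sigma}e^8$ that projects to $\sigma$. Then \emph{$\Sq^{16}$ is nonzero
on the bottom class of the cone of $g$.} In the first case, $h_3^2$ does not lift
to the $E_2$-term of the Moore spectrum, so $g$ must be detected by $h_4$ on the
bottom cell. In the second case, $h_3$ on the top cell has $d_2=h_0h_3^2$, which
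can be cancelled only by adding $h_4$ on the bottom cell.

\smallskip\noindent\emph{The case $(3,4)$.}
Lift $\sigma\colon S^7\to\Omega_0^\infty S^\infty$ by the section in (H1), to get
$x\in\pi_7^S(\RP^\infty)$ detected by $\hh_3$. The section commutes with
composition by Toda's element $\sigma'\in\pi_{14}(S^7)$, which stabilizes to
$2\sigma$ up to a unit. Since $2\sigma^2=0$, we get $x\circ2\sigma=0$. Extend $x$
over $S^7\cup_{2\sigma}e^{15}$ and compose with a suspension of $g$. In the cone
of the composite, $\Sq^{16}u^7\ne0$.

\smallskip\noindent\emph{The case $(2,4)$.}
Stably $\RP^3\simeq\RP^2\vee S^3$. The $4$-cell is attached by a multiple of
$\tilde\eta$ on the first summand and by $2$ on the second. Here $\tilde\eta$
generates $\pi_3^S(\RP^2)$ and projects to $\eta$.

We claim that $\tilde\eta\sigma^2=0$. As $\eta\sigma^2=0$, this element comes from
$\pi_{16}^S=\langle\eta^*,\eta\rho\rangle$ on the bottom cell. It has Adams
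filtration at least three, whereas $\eta^*$ and $\eta^*+\eta\rho$ have filtration
two on the bottom cell. It vanishes $K(1)$-locally, because $\sigma^2$ does,
whereas $\eta\rho$ on the bottom cell does not. This proves the claim.

Since also $2\sigma^2=0$, there is a map $f\colon S^{18}\to\RP^4$ that projects to
$\sigma^2$ on the top cell. Its projection to $\RP^4/\RP^2=S^3\cup_2e^4$ is a
suspension of a map $g$ as above. So $\Sq^{16}u^3\ne0$ in the cone of $f$.
\end{proof}

\section{Consequences}\label{sec:conseq}

\subsection{Lattice of $f$-vectors of cubical $d$-polytopes}

\begin{theorem}\label{thm:lattice}
Let $d\ge3$. For a cubical $d$-polytope, or a cubical PL $(d-1)$-sphere, either
all face numbers are even, or $d$ appears in the following table and the odd face
numbers are exactly the two listed there.
\begin{center}
\begin{tabular}{ll}
\toprule
dimension $d$ & odd face numbers\\
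\midrule
$4,\ 8$ & $f_{d-2},\ f_{d-1}$\\
$3,\ 7,\ 15,\ 31,\ 63,\ 127$ & $f_{d-3},\ f_{d-1}$\\
$2^b+1$ with $b\ge2$ & $f_2,\ f_4$\\
$11,\ 19$ & $f_4,\ f_6$\\
$23$ & $f_{12},\ f_{14}$\\
\bottomrule
\end{tabular}
\end{center}
Every case in the table is attained by a convex cubical polytope. The $f$-vectors
of the polytopes and those of the PL spheres have the same $\Z$-affine span. It
consists of all integer solutions of the cubical Dehn--Sommerville equations that
satisfy this parity condition.
\end{theorem}

\begin{proof}
For $d=3$, the condition follows from $f_1=2f_2$ and $f_0=f_2+2$. An odd example
is obtained by applying Theorem~\ref{thm:main} to a figure eight curve.

For $d\ge4$, the condition follows by applying Theorem~\ref{thm:parity} and
Proposition~\ref{prop:exist} to the dual immersion. Conversely, the classes
provided by Proposition~\ref{prop:exist} are represented by immersions, and
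Theorem~\ref{thm:main} turns these into polytopes with the listed parities.

The parity condition is preserved by $\Z$-affine combinations. All even solutions
lie in the span by Theorem~\ref{thm:BC}(ii). If $v$ is a solution with odd
entries, take a polytope $P$ with the same parities. Then $v-f(P)+f([0,1]^d)$ is
an even solution, so $v$ lies in the span as well.
\end{proof}

For $d=4$ this recovers the description of the lattice in \cite[Sect.~9.1]{SZ}.

\subsection{Vertices and facets}

\begin{corollary}
Every cubical polytope of dimension $d\ge4$, and every cubical PL sphere of
dimension at least three, has an even number of vertices.
\end{corollary}

For even $d$ this was proved by Blind \& Blind \cite{BB} for polytopes, and by
Babson \& Chan \cite{BC} for spheres. The case of odd $d$ answers the question of
Babson \& Chan for PL spheres. It depends only on Theorem~\ref{thm:parity}, and
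not on Section~\ref{sec:odd}.

\begin{corollary}
Let $d\ge3$. A cubical $d$-polytope with an odd number of facets exists if and
only if $d\in\{3,4,5,7,8,15,31,63,127\}$.
\end{corollary}

The case $d=5$ answers the question in \cite[Sect.~11]{SZ}. The excluded range
``$8\le d\le13$'' quoted there is the range of sphere dimensions from
\cite[Sect.~7]{BC}; in terms of the dimension of the polytope it is $9\le d\le14$.

\section{The next step}

Three questions are not settled here. First, Construction~\ref{con} starts from a
fine triangulation, and we have no useful bound on the size of the smallest odd
cubical $5$-polytope. Second, we have proved the congruences of
Theorem~\ref{thm:lattice} for PL spheres only; Babson \& Chan also ask about
arbitrary topological spheres. Third, our construction gives no control over the
geometry of a prescribed boundary. A relative version with such control would be
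needed to decide which cubical polytopes can be subdivided into convex cubes
without subdividing their boundary.

\end{document}
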